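\documentclass[leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{subsection}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\id}{{\rm id}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\crys}{{\rm crys}}
\newcommand{\Ha}{{\rm Ha}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
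\newcommand{\OO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}

\begin{document}

\title[Finiteness of cycle classes]{On the finiteness of algebraic cycle classes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the algebraic classes in the crystalline, de Rham and Hodge cohomology of a smooth projective variety over $\overline{\F}_p$ need not form a finitely generated group. Over a finitely generated field of characteristic $p$, we prove that there are only finitely many algebraic classes in de Rham and Hodge cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Our main result is the following.

\begin{thm}\label{thm-infinite}
Let $k$ be an algebraically closed field of characteristic $p>0$ with ring of Witt vectors $W$, and let $2\le r\le n-1$. There is a smooth projective variety $X$ of dimension $n$ over $k$, defined over $\F_p$, with the following properties.
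\begin{enumerate}
\item The cycle class maps
\[\CH^r(X)\to H^r(X,\Omega^r_X)\quad\text{and}\quad \CH^r(X)\to H^{2r}_{\dR}(X/k)\]
have infinite image.
\item The image of $\CH^r(X)\to H^{2r}_{\crys}(X/W)$ contains infinitely many torsion elements.
\end{enumerate}
In particular, none of the three images is finitely generated.
\end{thm}

This gives a negative answer to the question whether the theorem of the base extends to algebraic classes of higher codimension in these cohomology theories. The range of $r$ is optimal: for $r=1$ the three maps factor through the N\'eron--Severi group, and for $r=n$ through the degree. Over $\C$, finite generation holds for all $r$ by comparison with singular cohomology. In $\ell$-adic cohomology with $\ell\ne p$, the whole torsion subgroup is finite. Modulo torsion, crystalline cycle classes lie in the finitely generated $\Z_p$-module on which Frobenius acts by $p^r$. None of these arguments controls the torsion of crystalline cohomology, which is a $W$-module of finite length. Complex varieties with infinite Chow groups modulo a prime were found by Schoen \cite{Sch02} and Totaro \cite{To}, but there the cycles have only finitely many classes in cohomology with finite coefficients. We know of no earlier example as in Theorem \ref{thm-infinite}.

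The cycles that we construct need larger and larger fields of definition. This cannot be avoided.

\begin{thm}\label{thm-finite}
Let $K$ be a field which is finitely generated over $\F_p$, and let $X$ be a smooth proper $K$-scheme. Then, for every $r$, the images of $\CH^r(X)$ in $H^r(X,\Omega^r_{X/K})$ and in $H^{2r}_{\dR}(X/K)$ are finite.
\end{thm}

The statement is obvious if $K$ is finite. In general it is predicted by the conjectural finite generation of $\CH^r(X)$. It already fails over the perfect closure of $\F_p(u)$, see Remark \ref{rmk-perfect}. It has the following application.

\begin{thm}\label{thm-eigenvalues}
Let $X$ be a smooth, proper and geometrically connected scheme of dimension $n$ over a field $K$ of characteristic $p>0$.
\begin{enumerate}
\item The non-zero eigenvalues of a correspondence $\Gamma\in\CH^n(X\times X)$ on the spaces $H^j(X,\Omega^i_{X/K})$ and $H^i_{\dR}(X/K)$ are roots of unity.
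\item Every birational automorphism of $X$ acts on $H^j(X,\OO_X)$ with finite order. If $K$ is finitely generated, then the group of birational automorphisms acts through a finite quotient.
\end{enumerate}
\end{thm}

For $n\le 3$, Merici, R\"ulling and Saito \cite{MRS} proved (1) for graphs of rational maps acting on $H^j(X,\OO_X)$ and $H^j(X,\omega_X)$, and deduced the first part of (2). They construct invariant lattices by rigid analytic methods, and the bound on $n$ comes from resolution of singularities. For morphisms $X\to X$ acting on $H^j(X,\OO_X)$, the analytic lattice that they attribute to Bhatt works in every dimension. Theorem \ref{thm-eigenvalues} removes the bound on $n$ for rational maps as well.

As in \cite{MRS}, we consider one discrete valuation of the ground field at a time. Instead of constructing an invariant lattice, we bound the denominators of all cycle classes at once, using an arbitrary model.

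\begin{thm}\label{thm-integral}
Let $V$ be a discrete valuation ring of characteristic $p$ with fraction field $K$. Let $\sX$ be a proper $V$-scheme with smooth generic fiber $X$, and let $a$ be an element of $H^m(\sX,\Omega^m_{\sX/V})$ or of $H^{2m}(\sX,\Omega^\bullet_{\sX/V})$. Then, for every $m$-dimensional cycle $z$ on $X_{\bar K}$, the element
\[\langle \cl(z),a\rangle\in\bar K\]
is integral over $V$.
\end{thm}

Here $\langle\,,\rangle$ is the duality pairing, and $\Omega^\bullet_{\sX/V}$ is the complex of K\"ahler differentials. There is no assumption on the singularities of $\sX$.

Section \ref{sec-trace} expresses cycle classes through traces of differential forms, which is the input for Theorem \ref{thm-integral}. Section \ref{sec-forms} constructs an elliptic surface $S$ with a closed one-form that is non-zero on the general fiber. Section \ref{sec-isog} computes the pullback of this form along isogenies from a fixed elliptic curve $E$ to the fibers of $S$. For $n=3$, the variety of Theorem \ref{thm-infinite} is $S\times E$, and the cycles come from the graphs of these isogenies. The four theorems are proved in Section \ref{sec-proofs}.

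We leave the following questions open.
\begin{enumerate}
\item Does Theorem \ref{thm-finite} hold for crystalline cohomology modulo $p^N$ with $N\ge 2$?
\item For a fixed $X$ over $\overline{\F}_p$, do the eigenvalues in Theorem \ref{thm-eigenvalues}(1) all lie in one finite field?
\item Does the last assertion of Theorem \ref{thm-eigenvalues} hold over an algebraically closed field?
\end{enumerate}

\subsection*{Conventions}
All schemes are separated and of characteristic $p$. A variety is an integral scheme of finite type over a field. For a scheme $Y$ over a ring $V$ we write
\[H^i(Y)=H^i(Y,\Omega^\bullet_{Y/V}),\]
where $\Omega^\bullet_{Y/V}$ carries either the exterior derivative (the \emph{de Rham case}) or the zero differential (the \emph{Hodge case}). Statements about $H^i$ refer to both cases. If $X$ is smooth and proper over a field $K$, the class of a cycle $z$ on $X$ means the class of $z_{\bar K}$ in $H^*(X_{\bar K})=H^*(X)\otimes_K\bar K$. Smooth schemes are taken to be equidimensional, which is no loss of generality.

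\section{Traces and cycle classes}\label{sec-trace}

Let $V$ be a field or a discrete valuation ring, and set $P=\PP^m_V$. Let $\rho:Z\to P$ be a finite, surjective and generically \'etale morphism, with $Z$ integral. Denote by $L/F$ the extension of function fields. Since $\Omega^j_{L/V}=L\otimes_F\Omega^j_{F/V}$, the field trace gives maps
\[\Tr_{L/F}\otimes\id:\Omega^j_{L/V}\to\Omega^j_{F/V}.\]
They are linear over $\Omega^*_{F/V}$ and commute with $d$.

\begin{lemma}\label{lem-trace}
These maps induce a morphism of complexes
\[\tr_\rho:\rho_*\Omega^\bullet_{Z/V}\to\Omega^\bullet_{P/V}.\]
\end{lemma}

In degree $m$ this is the fundamental class of $\rho$, see \cite{ElZ}, \cite{Li}. The method of the proof, which is to normalize and work in codimension one, where the morphism is a complete intersection, is that of \cite[\S2]{CR15}.

\begin{proof}
The sheaves $\Omega^j_{P/V}$ are locally free and $P$ is normal. It therefore suffices to show that traces of forms on $Z$ are regular at the points of codimension one of $P$. Let $A$ be the local ring of such a point, and let $A'$ be its integral closure in $L$. It is finite over $A$ because $L/F$ is separable. We show that the trace maps $\Omega^j_{A'/V}$ into $\Omega^j_{A/V}$. The pairing $\Omega^j_{A/V}\times\Omega^{m-j}_{A/V}\to\Omega^m_{A/V}$ is perfect, so we may assume $j=m$.

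The map $A\to A'$ is a finite flat map of regular rings, hence a local complete intersection. Thus the Fitting ideal $\mathfrak d={\rm Fitt}_0(\Omega^1_{A'/A})$ is equal to the Dedekind different \cite[\S10]{Ku}. In particular,
\begin{equation}\label{eq-different}
\Tr_{L/F}(\mathfrak d^{-1})\subset A.
\end{equation}
Let $e_1,\dots,e_m$ be a basis of $\Omega^1_{A/V}$, and let $M$ be the image of $\Omega^1_{A'/V}$ in $\Omega^1_{L/V}$. Then $M$ is a projective $A'$-module of rank $m$. The module $M/\sum_i A'e_i$ is a quotient of $\Omega^1_{A'/A}$, so its Fitting ideal contains $\mathfrak d$. This means that
\[\textstyle\bigwedge^m M\subset \mathfrak d^{-1}\cdot e_1\wedge\dots\wedge e_m,\]
and we conclude by \eqref{eq-different}.
\end{proof}

\subsection{Cycle classes}\label{ss-classes}
Let $X$ be smooth and proper of dimension $n$ over an algebraically closed field $k$. We recall some standard facts. The conventions in the literature differ by signs that depend only on dimensions, and these play no role below.

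Cup product and the trace $\int_X:H^{2n}(X)\to k$ define a perfect pairing
\[\langle\,,\rangle:H^{2n-i}(X)\times H^i(X)\to k.\]
Let $\iota:Z\hookrightarrow X$ be a subvariety of dimension $m$ and codimension $r$. Gros \cite{Gr} attaches to $Z$ a class in logarithmic Hodge--Witt cohomology with supports in $Z$. It induces the crystalline class of $Z$, and compatible classes in $H^{2r}_Z(X,\Omega^{\ge r}_X)$ and $H^r_Z(X,\Omega^r_X)$. The latter give $\cl(Z)\in H^{2r}(X)$ in the de Rham and in the Hodge case. The de Rham class is the reduction of the crystalline class. These classes factor through rational equivalence, and the resulting action of correspondences is compatible with composition, see \cite{GM}, \cite[\S3.1]{CR11} and \cite[\S3]{CR12}.

Let $\omega_Z$ be the dualizing sheaf of $Z$. The fundamental class $\Omega^m_Z\to\omega_Z$ defines a linear map
\[\textstyle\int_Z:H^m(Z,\Omega^m_Z)\to k.\]
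For every smooth closed point $x\in Z$, its composition with $H^m_x(Z,\Omega^m_Z)\to H^m(Z,\Omega^m_Z)$ is the residue at $x$ \cite[\S0]{Li}. The class of $Z$ in $H^r_Z(X,\Omega^r_X)$ is the image of the fundamental class under
\[\Hom(\Omega^m_X|_Z,\omega_Z)=\Ext^r(\OO_Z,\Omega^r_X)\to H^r_Z(X,\Omega^r_X),\]
as in \cite{ElZ}. Indeed, an element of the last group is determined at the generic point of $Z$, where both classes are given by the symbol of $dt_1\wedge\dots\wedge dt_r/t_1\cdots t_r$ for local equations $t_i$ of $Z$. Consequently, pairing with this class is the map
\begin{equation}\label{eq-pairing}
H^m(Z,\iota^{-1}\Omega^m_X)\to H^m(Z,\Omega^m_Z)\xrightarrow{\int_Z}k.
\end{equation}

\begin{proposition}\label{prop-formula}
Let $\nu:Z'\to Z$ be a birational morphism from a projective variety, and let $\rho:Z'\to\PP^m_k$ be finite and generically \'etale. Then
\[\langle\cl(Z),a\rangle=\int_{\PP^m}\tr_\rho(\nu^*\iota^*a),\quad\text{for all } a\in H^{2m}(X).\]
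\end{proposition}

\begin{proof}
We may assume $m>0$. We first show that
\begin{equation}\label{eq-integrals}
\textstyle\int_Z=\int_{\PP^m}\circ\,\tr_\rho\circ\nu^*\quad\text{on } H^m(Z,\Omega^m_Z).
\end{equation}
Choose a smooth closed point $x\in Z$ over which $\nu$ is an isomorphism, such that $\rho$ is \'etale over the point $\rho(\nu^{-1}(x))$. The variety $Z\setminus\{x\}$ is not proper, so $H^m(Z\setminus\{x\},\Omega^m_Z)=0$ by Lichtenbaum's theorem \cite{Kl}. Hence $H^m_x(Z,\Omega^m_Z)\to H^m(Z,\Omega^m_Z)$ is surjective. On $H^m_x(Z,\Omega^m_Z)$, the map $\tr_\rho\circ\nu^*$ is induced by the isomorphism between the completed local rings of $Z$ and $\PP^m$. Thus both sides of \eqref{eq-integrals} restrict to the residue at $x$, and they are equal. In view of \eqref{eq-pairing}, this proves the Hodge case.

In the de Rham case, both sides of the formula depend only on the image of $a$ in $H^{2m}(Z,\iota^{-1}\Omega^{\le m}_X)$. For the left side this holds because $\cl(Z)$ comes from $H^{2r}_Z(X,\Omega^{\ge r}_X)$. For the right side it holds because $\Omega^j_{\PP^m}=0$ for $j>m$. Since $\dim Z=m$, we have $H^{2m}(Z,\iota^{-1}\Omega^{\le m-1}_X)=0$. So the image of $a$ comes from an element of $H^m(Z,\iota^{-1}\Omega^m_X)$, and we apply \eqref{eq-pairing} and \eqref{eq-integrals} to this element.
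\end{proof}

\section{Closed one-forms on elliptic surfaces}\label{sec-forms}

In this section and the next, $k$ is algebraically closed. The Frobenius pullback of a family has vanishing Kodaira--Spencer class. The use of this fact to produce global one-forms goes back to Raynaud and Szpiro, see \cite{Sz}. We need closed forms, and we have to deal with singular fibers.

\subsection{Setup}\label{ss-setup}
Let $B$ be a smooth projective curve over $k$. Let $\sE$ be an elliptic curve over $k(B)$ with non-constant $j$-invariant and with good or multiplicative reduction at every point of $B$. Denote by $\Sigma\subset B$ the reduced divisor of points of bad reduction. It is not empty, because $j$ has a pole. Let $\lambda$ be the line bundle on $B$ which is locally generated by the invariant differential of a minimal Weierstrass equation. We assume given a non-zero section
\[\sigma\in H^0(B,\lambda(-\Sigma)).\]
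Such a section always exists after replacing $\sE$ by a Frobenius twist $\sE^{(p^e)}$ with $e\gg0$. Indeed, $\deg\lambda>0$, and twisting preserves $\Sigma$ and replaces $\lambda$ by $\lambda^{\otimes p^e}$.

Let $\pi:S\to B$ be the minimal regular model of the further twist $\sE^{(p)}$. It is a smooth projective surface.

\begin{definition}\label{defn-omega}
Choose a Weierstrass equation for $\sE$ with coefficients $a_i\in k(B)$, and write $\sigma$ as $g\in k(B)$ times its invariant differential. Then $k(S)=k(B)(x,y)$, with the relation
\[F(x,y)=y^2+a_1^pxy+a_3^py-x^3-a_2^px^2-a_4^px-a_6^p=0.\]
Denoting partial derivatives by subscripts, we set
\[\omega=g^p\,\frac{dx}{F_y}\in\Omega^1_{k(S)/k}.\]
\end{definition}

Note that the differentials are taken over $k$, not over $k(B)$. A change of the Weierstrass equation for $\sE$ induces a change of $(x,y)$ whose coefficients are $p$-th powers. These are killed by $d$. So the usual transformation rule for $dx/F_y$ holds in $\Omega^1_{k(S)/k}$, and $\omega$ does not depend on the chosen equation.

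\begin{proposition}\label{prop-regular}
The form $\omega$ is closed, and it is regular on $S$.
\end{proposition}

\begin{proof}
The coefficients of $F$ are killed by $d$, so $F_x\,dx+F_y\,dy=0$. Neither $F_x$ nor $F_y$ is zero in $k(S)$, and we have
\begin{equation}\label{eq-eta}
\eta:=\frac{dx}{F_y}=-\frac{dy}{F_x}.
\end{equation}
For the same reason,
\begin{equation}\label{eq-hessian}
dF_x=F_{xx}\,dx+F_{xy}\,dy,\qquad dF_y=F_{xy}\,dx+F_{yy}\,dy.
\end{equation}
Hence $dF_y$ is a multiple of $dx$. It follows that $\eta$ and $\omega=g^p\eta$ are closed.

Let $D$ be a prime divisor on $S$, with local ring $R$, valuation $v$ and uniformizer $\varpi$. We have to show that $\omega\in\Omega^1_{R/k}$. Choose a closed point $b\in B$ with $\OO_{B,b}\subset R$, and use a Weierstrass equation for $\sE$ that is minimal at $b$. Then $g$ and the $a_i$ lie in $\OO_{B,b}$. The equation $F=0$ defines a projective cubic over $\OO_{B,b}$ whose closed fiber is smooth or nodal. We distinguish three cases, according to the center of $v$ on this cubic.

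\emph{The center lies on the zero section.} Put $z=x/y$, $w=1/y$ and $G(z,w)=w^3F(z/w,1/w)$. Then $z,w\in R$, and $G_w$ is a unit in $R$. By \eqref{eq-eta},
\[dz=y^{-2}(xF_x+yF_y)\,\eta=-G_w\,\eta.\]
Hence $\eta\in\Omega^1_{R/k}$.

\emph{The center lies in the affine part and is not a node.} Then $x,y\in R$, and one of $F_x,F_y$ is a unit in $R$. Again $\eta\in\Omega^1_{R/k}$, by \eqref{eq-eta}.

\emph{The center is the node of the closed fiber.} Then $b\in\Sigma$ and $v(g)\ge1$. The two tangent lines at a node are distinct. Therefore $F_{xx}F_{yy}-F_{xy}^2$ is a unit in $R$; this is also true for $p=2$. By \eqref{eq-hessian}, the forms $dx$ and $dy$ are $R$-linear combinations of $dF_x$ and $dF_y$. Setting $\mu=\min(v(F_x),v(F_y))$, we obtain
\[dx,\,dy\in\varpi^{\mu-1}\Omega^1_{R/k}.\]
One of the two denominators in \eqref{eq-eta} has valuation $\mu$. Thus $\eta\in\varpi^{-1}\Omega^1_{R/k}$, and $\omega=g^p\eta\in\Omega^1_{R/k}$.
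\end{proof}

\begin{example}\label{ex-explicit}
The following data are defined over $\F_p$. In both cases $B=\PP^1$, with coordinate $t$.
\begin{enumerate}
\item For odd $p$, let $\sE$ be the curve $y^2=x(x-1)(x-t^{2p^2})$. Its reduction is multiplicative at the points of $\Sigma=\{0,1,-1,\infty\}$ and good elsewhere. The divisor of the section $dx/y$ of $\lambda$ is $p^2\cdot\infty$. So we can take $\sigma=(t^3-t)\,dx/y$, and we get
\[S:\ y^2=x(x-1)(x-t^{2p^3}),\qquad \omega=(t^3-t)^p\,\frac{dx}{y}.\]
\item For $p=2$, let $\sE$ be the curve $y^2+xy+t^{12}y=x^3$. Its reduction is multiplicative at the zeros of $t^4+t$ and good elsewhere. The divisor of the section $dx/(x+t^{12})$ of $\lambda$ is $4\cdot\infty$. Multiplying this section by $t^4+t$ gives $\sigma$, and we get
\[S:\ y^2+xy+t^{24}y=x^3,\qquad \omega=(t^4+t)^2\,\frac{dx}{x+t^{24}}.\]
\end{enumerate}
\end{example}

\section{Isogenies}\label{sec-isog}

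\subsection{The Hasse invariant}\label{ss-hasse}
Let $E$ be an elliptic curve over $k$, and let $\theta$ be a non-zero regular one-form on $E$. The Hasse invariant $\Ha(E,\theta)\in k$ is defined by
\[C(\theta)=\Ha(E,\theta)^{1/p}\,\theta,\]
where $C$ is the Cartier operator. It is non-zero if and only if $E$ is ordinary. The operator $C$ is $p^{-1}$-linear and commutes with pullback. Hence, for $c\in k^\times$ and a separable isogeny $\varphi:E'\to E$, we have
\begin{equation}\label{eq-hasse}
\Ha(E,c\,\theta)=c^{1-p}\,\Ha(E,\theta),\qquad \Ha(E',\varphi^*\theta)=\Ha(E,\theta).
\end{equation}

If $\theta$ is the invariant differential of a Weierstrass equation, then $\Ha(E,\theta)$ is given by a universal polynomial $A\in\F_p[a_1,a_2,a_3,a_4,a_6]$. This polynomial is a modular form of weight $p-1$, and it does not vanish on nodal cubics \cite[12.4]{KM}. Explicitly, $A=a_1$ for $p=2$. For odd $p$ and the equation $y^2=f(x)$, it is the coefficient of $x^{p-1}$ in $f^{(p-1)/2}$.

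We keep the notation of \ref{ss-setup} and Definition \ref{defn-omega}, and set
\[h=g^{1-p}A(a_1,a_2,a_3,a_4,a_6)\in k(B).\]
This function is independent of the Weierstrass equation. Let $B^\circ\subset B\setminus\Sigma$ be the dense open subset on which $\sigma$ does not vanish.

\begin{lemma}\label{lem-h}
The function $h$ is not constant. For $b\in B^\circ(k)$, the restriction of $\omega$ to the elliptic curve $S_b=\pi^{-1}(b)$ is non-zero, and
\[\Ha(S_b,\omega|_{S_b})=h(b)^p.\]
\end{lemma}

\begin{proof}
Let $b\in B(k)$, and use an equation that is minimal at $b$. If $b\in\Sigma$, then $A(a_1,\dots,a_6)$ is a unit at $b$ and $g(b)=0$. So $h$ has a pole at $b$, which proves the first assertion. If $b\in B^\circ$, then $S_b$ is the Weierstrass curve with coefficients $a_i(b)^p$, and $\omega|_{S_b}$ is $g(b)^p$ times its invariant differential. The formula follows from \eqref{eq-hasse}, since $A$ has coefficients in $\F_p$.
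\end{proof}

\subsection{Graphs of isogenies}\label{ss-graphs}
Fix an ordinary elliptic curve $E$ over $k$, and a one-form $\theta$ with $\Ha(E,\theta)=1$. Let $b\in B^\circ(k)$, and let $\varphi:E\to S_b$ be a separable isogeny. Denote by $\Gamma_\varphi\subset S\times E$ the image of the closed immersion $(\varphi,\id)$, and consider the one-cycle
\[z_\varphi=[\Gamma_\varphi]-\deg(\varphi)\,[S_b\times\{0\}]-[\{\varphi(0)\}\times E].\]
Cycles of this shape, supported in special fibers, were used by Schoen \cite{Sch86} to study Griffiths groups in characteristic zero.

By Proposition \ref{prop-regular}, the form $\omega$ defines a class in $H^1(S)$, in the de Rham case as well as in the Hodge case. The class of $\theta$ in $H^1(E)$ is non-zero. Choose $\alpha\in H^1(E)$ with $\int_E\theta\cup\alpha=1$, and set
\[\gamma=\pr_1^*\omega\cup\pr_2^*\alpha\in H^2(S\times E).\]

\begin{proposition}\label{prop-value}
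\begin{enumerate}
\item The element $c_\varphi=\langle\cl(z_\varphi),\gamma\rangle\in k$ is non-zero and satisfies
\[c_\varphi^{\,1-p}=h(b)^p.\]
\item The class of $z_\varphi$ in $H^4_{\crys}(S\times E/W)$ is torsion.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $\varphi$ is separable, $\varphi^*\omega=c\,\theta$ with $c\in k^\times$. The class $\gamma$ restricts to zero on $S_b\times\{0\}$ and on $\{\varphi(0)\}\times E$. Hence
\[c_\varphi=\int_E\varphi^*\omega\cup\alpha=c.\]
By \eqref{eq-hasse} and Lemma \ref{lem-h},
\[c^{1-p}=\Ha(E,c\,\theta)=\Ha(S_b,\omega|_{S_b})=h(b)^p.\]

(2) Write $H^i_\Q(-)=H^i_{\crys}(-/W)\otimes\Q$. By Poincar\'e duality and the K\"unneth formula, it suffices to show that $z_\varphi$ pairs to zero with
\[H^2_\Q(S),\qquad H^2_\Q(E),\qquad\text{and}\qquad H^1_\Q(S)\otimes H^1_\Q(E).\]
For the first two spaces this holds because $\pr_{1*}z_\varphi=0$ and $\pr_{2*}z_\varphi=0$. For the third, it suffices to show that the restriction $H^1_\Q(S)\to H^1_\Q(S_b)$ is zero.

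The line bundle $R^1\pi_*\OO_S\cong\lambda^{\otimes -p}$ has negative degree, so $H^1(S,\OO_S)=H^1(B,\OO_B)$. The dimension of $H^1_\Q(S)$ is twice the dimension of the Picard variety of $S$ \cite[II.3.11]{Il}. It is therefore at most $\dim H^1_\Q(B)$. As $\pi$ has a section, $\pi^*:H^1_\Q(B)\to H^1_\Q(S)$ is injective, hence bijective. So every class in $H^1_\Q(S)$ vanishes on the fibers of $\pi$.
\end{proof}

\begin{lemma}\label{lem-many}
There are infinitely many $b\in B^\circ(k)$ for which a separable isogeny $E\to S_b$ exists.
\end{lemma}

\begin{proof}
The $j$-invariant of $S_b$ is a non-constant function of $b\in B^\circ$, so it omits only finitely many values. It therefore suffices to show that the quotients of $E$ by subgroups of prime order $\ell\ne p$, with $\ell$ varying, lie in infinitely many isomorphism classes.

Suppose that each of them is isomorphic to one of $E_1,\dots,E_s$. Since $E$ is ordinary, $\Hom(E,E_i)$ is a lattice of rank at most $2$, and the degree is a positive definite quadratic form on it. Such a form represents $\ell$ at most $O(\sqrt\ell)$ times. But $E$ has $\ell+1$ subgroups of order $\ell$, and each of them is the kernel of an isogeny of degree $\ell$ to some $E_i$. This is a contradiction for large $\ell$.
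\end{proof}

\section{Proofs}\label{sec-proofs}

\begin{proof}[\bf Proof of Theorem \ref{thm-infinite}]
Let $S$ be the surface of Example \ref{ex-explicit}, and let $E$ be an ordinary elliptic curve defined over $\F_p$. By Lemma \ref{lem-many}, there are pairwise distinct points $b_1,b_2,\ldots\in B^\circ(k)$ and separable isogenies $\varphi_i:E\to S_{b_i}$. The function $h$ is not constant by Lemma \ref{lem-h}. After passing to a subsequence, we may thus assume that the values $h(b_i)$ are pairwise distinct.

By Proposition \ref{prop-value}(1), the elements $\langle\cl(z_{\varphi_i}),\gamma\rangle$ are pairwise distinct. Hence the cycles $z_{\varphi_i}$ have pairwise distinct classes in the Hodge cohomology and in the de Rham cohomology of $S\times E$. Their crystalline classes reduce to their de Rham classes, so they are pairwise distinct as well. They are torsion by Proposition \ref{prop-value}(2). This proves (1) and (2) for $n=3$ and $r=2$.

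In general, take $X=S\times E\times\PP^{n-3}$ and the cycles $z_{\varphi_i}\times\Lambda$, where $\Lambda\subset\PP^{n-3}$ is a linear subspace of codimension $r-2$. The projective bundle formula gives (1) and (2). Each of the three images contains an infinite torsion subgroup, so none of them is finitely generated.
\end{proof}

\begin{remark}\label{rmk-perfect}
Let $K$ be the perfect closure of $\F_p(u)$, and let $k=\bar K$. Take $S$ as in Example \ref{ex-explicit}, and let $E$ be its fiber over $t=u$. Since $h\in\F_p(t)$ is not constant, $h(u)$ is transcendental over $\F_p$. In particular $E$ is ordinary. For $b_i=u^{1/p^i}$ we have $S_{b_i}^{(p^i)}=E$. The iterated Verschiebung $\varphi_i:E\to S_{b_i}$ is a separable isogeny defined over $K$, and the values $h(b_i)=h(u)^{1/p^i}$ are pairwise distinct. By Proposition \ref{prop-value}(1), the conclusion of Theorem \ref{thm-finite} fails for the threefold $S\times E$ over $K$.
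\end{remark}

\begin{proof}[\bf Proof of Theorem \ref{thm-integral}]
We may assume that $z=[Z]$ for a subvariety $Z\subset X_{\bar K}$. Let $\bar V$ be a valuation ring of $\bar K$ which dominates $V$. The integral closure of $V$ in $\bar K$ is the intersection of all such rings, so it suffices to show that $\langle\cl(Z),a\rangle\in\bar V$.

Choose a finite extension $K'/K$ over which $Z$ is defined, and set $V'=\bar V\cap K'$. This is a discrete valuation ring. Apply Chow's lemma to the closure of $Z$ in $\sX_{V'}$. We obtain an integral closed subscheme $\sZ\subset\PP^N_{V'}$, flat over $V'$, and a morphism $f:\sZ\to\sX_{V'}$ which maps $\sZ_{\bar K}$ birationally onto $Z$. The generic fiber of $\sZ$ is geometrically integral. Hence these properties are preserved when we enlarge $K'$.

We claim that there are linear forms $l_0,\dots,l_m$ with coefficients in $\bar V$ such that
\begin{enumerate}
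\item[(a)] they have no common zero on the special fiber of $\sZ_{\bar V}$;
\item[(b)] they define a generically \'etale map from $\sZ_{\bar K}$ to $\PP^m_{\bar K}$.
\end{enumerate}
Condition (a) can be satisfied, because the special fiber has dimension $m$ and the residue field of $\bar V$ is infinite. It depends only on the residues of the coefficients. The lifts of given residues are Zariski dense in the space of all coefficients over $\bar K$. Condition (b) holds on a non-empty open subset of this space, because $\sZ_{\bar K}$ is generically smooth. This proves the claim.

Enlarge $K'$ so that it contains the coefficients of the $l_i$. By (a) and properness, they define a morphism
\[\rho:\sZ\to\PP^m_{V'}.\]
It is finite, since $\rho^*\OO(1)$ is ample, and it is surjective and generically \'etale by (b). Lemma \ref{lem-trace} gives an element
\[\tr_\rho(f^*a)\in H^{2m}(\PP^m_{V'})=V'\cdot c_1(\OO(1))^m.\]
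The trace is compatible with extension of scalars from $V'$ to $\bar K$. So, by Proposition \ref{prop-formula}, the coefficient of $c_1(\OO(1))^m$ in this element is $\langle\cl(Z),a\rangle$. Hence $\langle\cl(Z),a\rangle\in V'\subset\bar V$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-finite}]
Set $m=\dim X-r$. The space $H^{2m}(X)$ is finite dimensional and the duality pairing is perfect. It is therefore enough to fix $a\in H^{2m}(X)$ and to show that $\langle\cl(z),a\rangle$ takes finitely many values as $z$ runs through the $m$-cycles on $X$. In the Hodge case we may assume that $a\in H^m(X,\Omega^m_{X/K})$.

\emph{Step 1: The values lie in $K$.} Let $K^s$ be the separable closure of $K$, and let $Z$ be an $m$-dimensional subvariety of $X_{K^s}$. The cycle of $Z_{\bar K}$ is $p^e$ times a subvariety, for some $e\ge0$. If $e>0$, its class is zero. If $e=0$, then $Z$ is geometrically integral. As $K^s$ is infinite, morphisms $\nu$ and $\rho$ as in Proposition \ref{prop-formula} can then be chosen over $K^s$. In both cases $\langle\cl(Z),a\rangle\in K^s$. For a cycle $z$ on $X$, the element $\langle\cl(z),a\rangle$ thus lies in $K^s$. It is fixed by ${\rm Aut}(\bar K/K)$, so it lies in $K$.

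\emph{Step 2: The values have bounded poles.} Write $K$ as the function field of a normal projective variety $T$ over $\F_p$. By spreading out and Nagata's compactification theorem, there is a proper morphism $\sX\to T$ with generic fiber $X$. Cover $T$ by finitely many affine open subsets $U_i$. We have
\[H^{2m}(\sX_{U_i},\Omega^\bullet_{\sX/T})\otimes_{\OO(U_i)}K=H^{2m}(X).\]
Hence there are non-zero $f_i\in\OO(U_i)$ such that $f_ia$ extends to $\sX_{U_i}$. Apply Theorem \ref{thm-integral} to the local rings of $U_i$ at its points of codimension one. Together with Step 1 and the normality of $T$, this gives
\[f_i\cdot\langle\cl(z),a\rangle\in\OO(U_i),\quad\text{for all $i$ and all $z$.}\]
Choose a Weil divisor $D$ on $T$ such that $D|_{U_i}\ge{\rm div}(f_i)|_{U_i}$ for all $i$. Then all the values $\langle\cl(z),a\rangle$ lie in $H^0(T,\OO_T(D))$, which is a finite dimensional vector space over $\F_p$.
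\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-eigenvalues}]
(1) The scheme $X$ and the correspondence $\Gamma$ are defined over a finitely generated subfield of $K$, so we may assume that $K$ is finitely generated. All powers of $\Gamma$ under composition lie in $\CH^n(X\times X)$. By Theorem \ref{thm-finite} for $X\times X$, they have only finitely many cohomology classes. Hence the operator $\Gamma^*$ satisfies $(\Gamma^*)^u=(\Gamma^*)^v$ for some $u>v\ge0$, on each of the spaces in question. This implies (1).

(2) By \cite[Theorem~3.1.8 and Proposition~3.2.2]{CR11}, the closures of graphs define an action of the group of birational automorphisms on $H^j(X,\OO_X)$. An invertible operator with $(\Gamma^*)^u=(\Gamma^*)^v$ for some $u>v$ has finite order. If $K$ is finitely generated, then all graph closures are cycles on $X\times X$ over $K$, and by Theorem \ref{thm-finite} they induce only finitely many operators.
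\end{proof}

\begin{thebibliography}{MRS26}

\bibitem[CR11]{CR11}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem[CR12]{CR12}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Hodge--Witt cohomology and Witt-rational singularities}, Doc. Math. \textbf{17} (2012), 663--781.

\bibitem[CR15]{CR15}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compos. Math. \textbf{151} (2015), 2131--2144.

\bibitem[ElZ78]{ElZ}
F.~El~Zein, \emph{Complexe dualisant et applications \`a la classe fondamentale d'un cycle}, M\'em. Soc. Math. France \textbf{58} (1978).

\bibitem[GM87]{GM}
H.~Gillet and W.~Messing, \emph{Cycle classes and Riemann--Roch for crystalline cohomology}, Duke Math. J. \textbf{55} (1987), 501--538.

\bibitem[Gro85]{Gr}
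M.~Gros, \emph{Classes de Chern et classes de cycles en cohomologie de Hodge--Witt logarithmique}, M\'em. Soc. Math. France (N.S.) \textbf{21} (1985).

\bibitem[Ill79]{Il}
L.~Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 501--661.

\bibitem[KM85]{KM}
N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. \textbf{108}, Princeton University Press, 1985.

\bibitem[Kle67]{Kl}
S.~Kleiman, \emph{On the vanishing of $H^n(X,F)$ for an $n$-dimensional variety}, Proc. Amer. Math. Soc. \textbf{18} (1967), 940--944.

\bibitem[Kun86]{Ku}
E.~Kunz, \emph{K\"ahler differentials}, Vieweg, Braunschweig, 1986.

\bibitem[Lip84]{Li}
J.~Lipman, \emph{Dualizing sheaves, differentials and residues on algebraic varieties}, Ast\'erisque \textbf{117} (1984).

\bibitem[MRS26]{MRS}
A.~Merici, K.~R\"ulling and S.~Saito, \emph{Birational and $\mathbf{A}^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields}, preprint (2026), arXiv:2605.22046.

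\bibitem[Sch86]{Sch86}
C.~Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. \textbf{53} (1986), 771--794.

\bibitem[Sch02]{Sch02}
C.~Schoen, \emph{Complex varieties for which the Chow group mod $n$ is not finite}, J. Algebraic Geom. \textbf{11} (2002), 41--100.

\bibitem[Szp81]{Sz}
L.~Szpiro (ed.), \emph{S\'eminaire sur les pinceaux de courbes de genre au moins deux}, Ast\'erisque \textbf{86} (1981).

\bibitem[Tot16]{To}
B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo $2$}, Ann. of Math. (2) \textbf{183} (2016), 363--375.

\end{thebibliography}

\end{document}
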